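\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{thme}{Theorem}
\newtheorem{coro}[thme]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\oInt}{\overline{Int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
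\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\oti}{\otimes}

\title[Rohlin towers and automatic continuity]
{Rohlin towers and automatic continuity of automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every homomorphism from the automorphism group of the
injective type II$_1$ factor into a separable topological group is
continuous. The same holds for the Cuntz algebra $\cO_2$ and for the
injective type III$_1$ factor. The first two results answer questions
of Sabok. For an arbitrary infinite factor with separable predual, the
approximately inner automorphism group has this property exactly when
the factor is full or McDuff. The proof adapts the averaging along
Rohlin towers that is used to classify Rohlin flows.
\end{abstract}

\maketitle

\section{Introduction}

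A Polish group has the \emph{automatic continuity property} if every
homomorphism from it into a separable topological group is continuous.
The aim of this paper is to establish this property for automorphism
groups of operator algebras, by a method that comes from the
classification of flows.

The property is known for the symmetry groups of several classical
objects. Kechris and Rosendal proved it for the group $S_\infty$ of
all permutations of $\N$ \cite{KR}, and Rosendal and Solecki for
certain homeomorphism groups \cite{RS}. Ben Yaacov, Berenstein and
Melleray treated the automorphism group of a non-atomic standard
probability space \cite{BBM}, and Tsankov the unitary group of
$\ell^2$ \cite{Ts}. Sabok found a common approach to the last two
results which also covers the Urysohn space \cite{Sab}. He asked
whether the automorphism groups of the injective type II$_1$ factor
$\cR_0$ and of the Cuntz algebra $\cO_2$ have the property.

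Among operator algebras, the results of \cite{BBM,Ts} concern abelian
algebras and type I factors. In the type II$_1$ setting, the closest
results we know are about groups of inner symmetries. Kittrell and
Tsankov proved automatic continuity for full groups of ergodic
probability measure preserving equivalence relations \cite{KT}. Dowerk
and Thom proved it for the projective unitary group of a II$_1$
factor, provided that the target has a basis of conjugation invariant
neighborhoods \cite{DT}. To our knowledge, Sabok's two questions have
remained open.

Our main theorem answers both (Theorem \ref{thm:main}). We write
$\cR_\infty$ for the injective type III$_1$ factor.

\begin{thme}
The groups $\Aut(\cR_0)$, $\Aut(\cO_2)$ and $\Aut(\cR_\infty)$ have
the automatic continuity property.
\end{thme}

For infinite algebras, neither injectivity nor nuclearity is needed if
we consider the group $\oInt$ of approximately inner automorphisms
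(Theorem \ref{thm:infinite}).

\begin{thme}
Let $\cM$ be an infinite factor with separable predual. Then
$\oInt(\cM)$ has the automatic continuity property if and only if
$\cM$ is full or McDuff. The property also holds for $\oInt(\cA)$
whenever $\cA$ is a separable unital C$^*$-algebra with
$\cA\cong\cA\oti\cO_2$.
\end{thme}

One consequence is purely algebraic (Corollary \ref{cor:out}).

\begin{coro}
The groups $\Out(\cR_0)$, $\Out(\cO_2)$ and $\Out(\cR_\infty)$ have no
proper subgroup of countable index and no non-trivial unitary
representation on a separable Hilbert space.
\end{coro}

Our starting point is the classification of Rohlin flows by Masuda and
Tomatsu \cite{MT}, which builds on \cite{Ki,EK}. They average a
cocycle along a Rohlin tower in the central sequence algebra. This
writes the cocycle approximately as a coboundary, and the solution is
almost central when the cocycle is. An intertwining argument then
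turns the approximate solutions into an exact one. See \cite{Sh,HM}
for later work on the classification side.

We use this scheme to write a whole sequence of automorphisms
$\alpha_n\to\id$ in terms of finitely many fixed automorphisms. The
other ingredients of the expression are automorphisms of remote tensor
factors, which every homomorphism sends close to $1$, and inner
automorphisms by unitaries close to $1$. The averaged unitaries must
now serve many $n$ at once. This is a coboundary problem for a free
group, where no F\o lner set is available. We solve it with a tower
whose levels are long words with one marked position.

It remains to treat unitaries close to $1$. For properly infinite
algebras this can be done inside the unitary group. For $\cR_0$ we
again use outer automorphisms, through small unitaries that are built
from the flip and commute with a diagonal action.

The sections are arranged as follows. Section 2 fixes notation and
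deals with remote tensor factors. In Section 3, we construct the
towers and reduce the problem to inner automorphisms. These are
studied in Section 4 for $\cR_0$, and in Section 5 for properly
infinite algebras. Section 6 contains the main theorems and their
applications, and Section 7 lists the cases left open.

\section{Preliminary}

All factors have separable preduals, and all topological groups are
Hausdorff. The letter $H$ always denotes a separable topological
group.

\subsection{Notation}
Let $\cA$ be a factor or a separable unital C$^*$-algebra. In the
first case, we give the unitary group $U(\cA)$ the strong topology and
$\Aut(\cA)$ the $u$-topology. In the second case, we use the norm and
point-norm topologies. These groups are Polish. The map
$\Ad\colon U(\cA)\to\Aut(\cA)$ and the action
$\Aut(\cA)\times U(\cA)\to U(\cA)$ are continuous. The range of $\Ad$
is $\Int(\cA)$, its closure is $\oInt(\cA)$, and
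$\Out(\cA):=\Aut(\cA)/\Int(\cA)$. A factor $\cM$ is \emph{full} if
$\Int(\cM)$ is closed, and \emph{McDuff} if $\cM\cong\cM\oti\cR_0$.

A unitary $u$ is \emph{supported} on a projection $q$ if $u(1-q)=1-q$.
We identify the group of such unitaries with $U(q\cA q)$. In a factor,
the smallest such $q$ is denoted by $s(u)$.

We will use the theorem of Graves \cite{Gr} in the following form. Let
$\Phi$ be a $C^1$ map from a real Banach space into the unitary group
of a unital C$^*$-algebra $\cA$, with $\Phi(0)=1$. If the derivative
at $0$ maps onto $i\cA_\sa$, then the image of every neighborhood of
$0$ is a norm neighborhood of $1$.

\subsection{Homomorphisms into separable groups}
Let $\pi\colon\Gamma\to H$ be a homomorphism from a group $\Gamma$. A
\emph{$\pi$-neighborhood} is a set $W=\pi^{-1}(V)$, where $V$ is a
symmetric open neighborhood of $1$ in $H$. For each $c\in\N$, every
$\pi$-neighborhood contains the $c$-th power of another one. Hence an
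exponent that does not depend on $W$ is harmless.

Countably many left translates of $W$ cover $\Gamma$. Indeed, take a
neighborhood $V_1$ with $V_1^{-1}V_1\subset V$, cover $H$ by countably
many sets $h_lV_1$, and pick a point in each non-empty
$\pi^{-1}(h_lV_1)$. By symmetry, the same is true for right
translates. If $(g_t)_{t\in\R}$ is a one-parameter subgroup and $a>0$,
then $g_t$ and $g_{t'}$ lie in one left translate for some distinct
$t,t'\in(0,a)$. Thus
\begin{equation}\label{eq:onepar}
g_t\in W^2\quad\mbox{for some }t\in(0,a).
\end{equation}

The next lemma is the standard diagonal argument of \cite{DNT,RS}.

\begin{lem}\label{lem:diag}
Let $\Gamma_l$, $l\in\N$, be groups with subsets $K_l\ni1$. Let
$\Lambda$ be a subgroup of $\prod_l\Gamma_l$ containing $\prod_lK_l$,
let $\pi\colon\Lambda\to H$ be a homomorphism, and let $W$ be a
$\pi$-neighborhood. Then for some $l$, every element of $K_l$ is the
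$l$-th coordinate of an element of $W^2$.
\end{lem}
\begin{proof}
Write $\Lambda=\bigcup_lg_lW$. Suppose that for each $l$, some
$x_l\in K_l$ is not the $l$-th coordinate of an element of $g_lW$.
Then $(x_l)_l$ lies in no $g_lW$, which is absurd. So for some $l$,
each $x\in K_l$ is the $l$-th coordinate of some $y_x\in g_lW$. Now
take $y_1^{-1}y_x\in W^2$.
\end{proof}

\subsection{Tensor decompositions and central sequences}
\label{subsect:setting}
We treat two cases in parallel.
\begin{itemize}
\item[(W)] $\cA$ is a McDuff factor. We write $\cA=\cN\oti\cD$, where
$\cD=\bigotimes_{j\in\N}(M_2,\mathrm{tr})\cong\cR_0$ has the trace
$\tau$. We fix a faithful normal state $\varphi=\varphi_0\oti\tau$,
and put $E:=\cA_*$.
\item[(C)] $\cA$ is a separable unital C$^*$-algebra with
$\cA\cong\cA\oti\cO_2$. We write $\cA=\cN\oti\cD$, where
$\cD=\bigotimes_{j\in\N}\cO_2$, and put $E:=\cA$.
\end{itemize}
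We need the following facts on $\cO_2$; see \cite{Cu} and
\cite[Chapter 5]{Ro}. It is isomorphic to $\bigotimes_\N\cO_2$ and to
every $\cO_2\oti M_L$. Its unitary group is connected, and its
projections other than $0$ and $1$ are unitarily equivalent. All its
automorphisms are approximately inner, as are those of $\cR_0$.

Put $G:=\oInt(\cA)$. For $J\subset\N$, let $\cD_J$ be the tensor
product over $J$, and let $G_J$ be $\Aut(\cD_J)$ acting trivially on
the other tensor factors. This is a closed subgroup of $G$. We set
\[
J_n:=\{j\in\N\mid j\mbox{ is even and }j\geq n\}.
\]
An element of $\cA$ is \emph{local} if it lies in
$\cN\oti\cD_{[1,m]}$ for some $m$. The local unitaries form a dense
subgroup $U_0$ of $U(\cA)$, so $\Ad U_0$ is dense in $G$.

A bounded sequence $(x^\nu)_\nu$ in $\cA$ is \emph{central} if
$\|[x^\nu,\xi]\|\to0$ for all $\xi\in E$. Central sequences form a
C$^*$-algebra, which contains every bounded sequence with
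$x^\nu\in\cD_{[\nu,\infty)}$. A sequence of unitaries is central if
and only if $\Ad x^\nu\to\id$.

\begin{rem}\label{rem:commute}
Consider the group of sequences $(x^\nu)_\nu$ in $U(\cA)$ for which
$\Ad x^\nu$ converges in $G$. Since $G$ acts continuously on $U(\cA)$,
the sequences tending to $1$ form a normal subgroup. For the same
reason, constant sequences commute with central sequences modulo this
subgroup.
\end{rem}

\subsection{Elements with remote support}
The following lemma applies to two families of groups.
\begin{enumerate}
\item $\Gamma=G$ and $\Gamma_J=G_J$ as above.
\item $\Gamma=U(B(\ell^2)\oti\cN)$ for a factor $\cN$, and $\Gamma_J$
consists of the unitaries supported on $\sum_{j\in J}e_{jj}\oti1$.
\end{enumerate}
In each case $S_\infty$ is a subgroup of $\Gamma$ in the obvious way,
and $\sigma\Gamma_J\sigma^{-1}=\Gamma_{\sigma(J)}$. For disjoint sets
$L_l$, the full product $\prod_l\Gamma_{L_l}$ embeds in $\Gamma$, by
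tensor products in (1) and by direct sums in (2).

\begin{lem}\label{lem:tail}
Let $\pi\colon\Gamma\to H$ be a homomorphism and $W$ a
$\pi$-neighborhood. There is $m$ such that $\Gamma_J\subset W$ for
every $J\subset[m,\infty)$ with infinite complement.
\end{lem}
\begin{proof}
It is enough to get $\Gamma_J\subset W^8$. Every homomorphism
$S_\infty\to H$ is continuous \cite{KR}. Hence $W$ contains all
permutations of $[m,\infty)$ for some $m$. Split $[m,\infty)$ into
infinitely many infinite sets. By Lemma \ref{lem:diag}, one of them,
say $L$, has the following property: for each $\theta\in\Gamma_L$
there is $\theta'\in\Gamma_{\N\setminus L}$ with
$\theta\theta'\in W^2$.

Identify $L$ with $\Z\times\N$, and put $L^0:=\{0\}\times\N$. Let
$\sigma\in W$ shift the first coordinate and fix $\N\setminus L$.
Given $\beta\in\Gamma_{L^0}$, put
$\theta:=\prod_{r\geq0}\sigma^r\beta\sigma^{-r}\in\Gamma_L$. Since
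$\theta'$ commutes with $\theta$ and $\sigma$,
\[
\beta=\theta\sigma\theta^{-1}\sigma^{-1}
=(\theta\theta')\sigma(\theta\theta')^{-1}\sigma^{-1}\in W^6.
\]
Any $J$ as in the statement is moved into $L^0$ by a permutation of
$[m,\infty)$. Thus $\Gamma_J\subset W^8$.
\end{proof}

\section{Reduction to inner automorphisms}

In this section, $\cA$ is as in (W) or (C).

\subsection{Averaging along Rohlin towers}
Let us recall the device of \cite[\S5]{MT} in its simplest form.
Suppose that a unitary $z$ cyclically permutes projections
$p_0,\dots,p_{L-1}$ with sum $1$, and that a unitary $e$ commutes with
all of these elements. The average $b=\sum_je^jp_j$ satisfies
$bzb^*z^*=e$ off one level of the tower. Moreover $b$ is almost
central when $e$ and the tower are. We need a version for $N$
unitaries in which the number of averages does not depend on $N$.

\begin{prop}\label{prop:tower}
Let $(e_n^\nu)_\nu$, $1\leq n\leq N$, be central sequences in $U_0$.
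Then there are central sequences $(b_k^\nu)_\nu$ in $U_0$,
$1\leq k\leq4$, and local unitaries $z_{n,k}^\nu\in\cD_{J_\nu}$ such
that $b_1^\nu b_2^\nu b_3^\nu b_4^\nu=1$ and
\begin{equation}\label{eq:tower}
r_n^\nu:=\Big(\prod_{k=1}^4\Ad z_{n,k}^\nu(b_k^\nu)\Big)(e_n^\nu)^*
\longrightarrow1
\quad\mbox{in }U(\cA)\mbox{ for all }n\leq N.
\end{equation}
\end{prop}
\begin{proof}
Fix $\eta>0$. It suffices to obtain, in place of \eqref{eq:tower}, the
bound $\|r_n^\nu-1\|_\varphi\leq\eta$ in case (W) and
$\|r_n^\nu-1\|\leq\eta$ in case (C), for all $n$ and $\nu$. Indeed, we
can then let $\eta$ tend to $0$ so slowly with $\nu$ that
$\Ad b_k^\nu\to\id$ still holds. We drop $\nu$ from the notation.

\medskip\noindent
{\bf Case (W).}
After adding some unitaries equal to $1$, we may assume that $N+1$ is
a power of $2$. Put $e_0:=1$. Let $L$ be a power of $2$, and set
\[
X:=\{0,\dots,N\}^L,\qquad
\Omega:=\{(j,a)\in\{1,\dots,L\}\times X\mid a_j=0\}.
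\]
For $0\leq n\leq N$, let $f_n(j,a)\in X$ be the word $a$ with its
$j$-th letter replaced by $n$. The fiber of $f_n\colon\Omega\to X$
over $a$ has $m_n(a)$ points, where $m_n(a)$ is the number of
occurrences of $n$ in $a$.

Let $n\geq1$. By matching the fibers of $f_n$ and $f_0$ as far as
possible, we get a permutation $\sigma_n$ of $\Omega$ such that
$f_0\circ\sigma_n=f_n$ outside a set $\Omega_n$ of cardinality
$\frac12\sum_a|m_n(a)-m_0(a)|$. For the uniform probability on $X$,
the function $m_n-m_0$ has mean $0$ and variance $2L/(N+1)$. Since
$|\Omega|=|X|L/(N+1)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:bad}
\frac{|\Omega_n|}{|\Omega|}\leq\Big(\frac{N+1}{2L}\Big)^{1/2}.
\end{equation}

As $|\Omega|$ is a power of $2$, there is a finite set
$I\subset J_\nu$ such that $\cD_I\cong B(\ell^2(\Omega))$ and $\cD_I$
commutes with all $e_n$. Let $(p_\omega)_{\omega\in\Omega}$ be its
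diagonal minimal projections. Let $z_n\in\cD_I$ be a unitary with
$z_np_{\sigma_n(\omega)}z_n^*=p_\omega$. Define two averages along
this tower:
\[
b:=\sum_{(j,a)\in\Omega}e_{a_1}\cdots e_{a_L}\,p_{(j,a)},\qquad
c:=\sum_{(j,a)\in\Omega}e_{a_1}\cdots e_{a_{j-1}}\,p_{(j,a)}.
\]
For $\omega=(j,a)\notin\Omega_n$, we have
\[
z_nbz_n^*\,p_\omega
=e_{a_1}\cdots e_{a_{j-1}}\,e_n\,e_{a_{j+1}}\cdots e_{a_L}\,p_\omega.
\]
Since $e_{a_j}=1$, it follows that
$c^*(z_nbz_n^*)b^*c\,p_\omega=e_np_\omega$.

Put $(b_1,b_2,b_3,b_4):=(c^*,b,b^*,c)$, $z_{n,2}:=z_n$, and
$z_{n,k}:=1$ for $k\neq2$. Then $r_n$ is supported on
$\sum_{\omega\in\Omega_n}p_\omega$, so
$\|r_n-1\|_\varphi^2\leq4|\Omega_n|/|\Omega|$. By \eqref{eq:bad}, this
is at most $\eta^2$ for an $L$ that depends only on $N$ and $\eta$.
Finally, $b$ and $c$ are fixed polynomials in the central sequences
$e_n$ and $p_\omega$. Hence they are central.

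\medskip\noindent
{\bf Case (C).}
Here the error has to be spread over the tower, by a technique
familiar from \cite{HR,Ro}. Let $\zeta\in C(\T)$ be the identity
function. For a projection $p\in\cO_2$, put
$\ell_p:=\zeta p+1-p\in C(\T)\oti\cO_2$. The unitaries $\ell_p$ with
$p\neq0,1$ are mutually homotopic. Write $1=p_1+p_2+p_3$ with non-zero
projections. Then $\ell_{p_1}$ is homotopic to
$\ell_{p_1+p_2}=\ell_{p_1}\ell_{p_2}$. So all these unitaries are
homotopic to $1$, and so is $\zeta=\ell_{p_1}\ell_{p_2}\ell_{p_3}$.

Take a continuous unitary path $(h_t)_{t\in[0,1]}$ in $C(\T,\cO_2)$
from $1$ to $\zeta$. For $L\in\N$, put
\[
w_j:=\zeta^j\,h_{j/L}(\zeta^L)^*\quad(0\leq j\leq L),\qquad
w:=\sum_{j=1}^Lw_j\oti e_{jj}\in C(\T)\oti\cO_2\oti M_L.
\]
Note that $w_0=w_L=1$. If $x\in M_L$ is the cyclic shift, then
$wxw^*x^*=\sum_jw_jw_{j-1}^*\oti e_{jj}$. We have
$\|w_jw_{j-1}^*-\zeta\|\leq\|h_{j/L}-h_{(j-1)/L}\|$, which is at most
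$\eta$ for large $L$. Identifying $\cO_2\oti M_L$ with $\cO_2$, we
obtain unitaries $w\in C(\T)\oti\cO_2$ and $x\in\cO_2$, independent of
$\nu$, with
\begin{equation}\label{eq:O2}
\|wxw^*x^*-\zeta\|\leq\eta.
\end{equation}

Choose distinct $j,j'\in J_\nu$ such that $\cD_{\{j,j'\}}$ commutes
with all $e_n$. Regard $x$ as an element of $\cD_{\{j\}}$. Let
$w(e_n)$ be the image of $w$ under the $*$-homomorphism that sends
$\zeta$ to $e_n$ and identifies $\cO_2$ with $\cD_{\{j\}}$.
Approximating $w$ by Laurent polynomials in $\zeta$, we see that
$w(e_n)$ is central. Take non-zero projections
$q_0,\dots,q_N\in\cD_{\{j'\}}$ with sum $1$, and put
\[
b:=q_0+\sum_{n=1}^Nw(e_n)q_n,\qquad
(b_1,b_2,b_3,b_4):=(b,b^*,b,b^*).
\]
Let $p$ be $q_0$ or $1-q_0$. Take a unitary $t\in\cD_{\{j'\}}$ with
$tq_nt^*=p$, and put $t':=(xp+1-p)t$. Then
\[
\Ad t(b)\,\Ad t'(b^*)=w(e_n)xw(e_n)^*x^*\,p+1-p.
\]
Let $(z_{n,1},z_{n,2})$ and $(z_{n,3},z_{n,4})$ be the pairs $(t,t')$
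for the two choices of $p$. The product in \eqref{eq:tower} is then
$w(e_n)xw(e_n)^*x^*$, and \eqref{eq:O2} gives $\|r_n-1\|\leq\eta$.
\end{proof}

\subsection{Perturbation of systems}
Fix complete compatible metrics $d_G$ on $G$ and $d_U$ on $U(\cA)$.

\begin{defn}
A \emph{system of rank at most $N$} is a family $\Sigma$ of unitaries
\[
B_k\in U_0,\qquad y_{n,k}\in U_0\cap\cD_{J_n},\qquad u_n\in U(\cA)
\qquad(n\in\N,\ 1\leq k\leq4)
\]
such that $y_{n,k}=u_n=1$ for $n>N$. We put
\[
g_n(\Sigma):=\Big(\prod_{k=1}^4y_{n,k}B_ky_{n,k}^*\Big)
(B_1B_2B_3B_4)^*,\qquad
v_n(\Sigma):=u_ng_n(\Sigma).
\]
The distance $d(\Sigma,\Sigma')$ between two systems is the maximum of
all the numbers $d_G(\Ad B_k,\Ad B_k')$,
$d_G(\Ad y_{n,k},\Ad y_{n,k}')$ and $d_U(u_n,u_n')$.
\end{defn}

Note that $v_n(\Sigma)=1$ for $n>N$.

\begin{lem}\label{lem:perturb}
Let $\Sigma$ be a system of rank at most $N$, and let $\vep>0$. There
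is an open neighborhood $O$ of $\id$ in $G$ with the following
property. If $e_1,\dots,e_N\in U_0$ and $\Ad e_n\in O$ for all $n$,
then some system $\Sigma'$ of rank at most $N$ satisfies
\[
d(\Sigma,\Sigma')<\vep,\qquad
v_n(\Sigma')=v_n(\Sigma)e_n\quad\mbox{for all }n\leq N.
\]
\end{lem}
\begin{proof}
If there is no such $O$, we find central sequences $(e_n^\nu)_\nu$ in
$U_0$ such that the conclusion fails for every $\nu$. Apply
Proposition \ref{prop:tower}. For $\nu\geq N$ and $n\leq N$, put
\[
B_k^\nu:=B_kb_k^\nu,\qquad y_{n,k}^\nu:=y_{n,k}z_{n,k}^\nu,
\]
and let $g_n^\nu$ be the word $g_n$ formed from these unitaries. The
sequences $b_k^\nu$ and $z_{n,k}^\nu$ are central. By Remark
\ref{rem:commute}, modulo sequences tending to $1$ we have
\[
g_n^\nu\equiv
g_n(\Sigma)\Big(\prod_{k=1}^4\Ad z_{n,k}^\nu(b_k^\nu)\Big)
(b_1^\nu b_2^\nu b_3^\nu b_4^\nu)^*
\equiv g_n(\Sigma)e_n^\nu.
\]
Hence $u_n^\nu:=u_ng_n(\Sigma)e_n^\nu(g_n^\nu)^*$ converges to $u_n$.
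These data form systems $\Sigma^\nu$ of rank at most $N$ with
$v_n(\Sigma^\nu)=v_n(\Sigma)e_n^\nu$ and $d(\Sigma,\Sigma^\nu)\to0$.
This contradicts the choice of the $e_n^\nu$.
\end{proof}

\subsection{Intertwining argument}
The neighborhood in Lemma \ref{lem:perturb} depends on the system. As
in \cite{EK} and \cite[\S5]{MT}, we therefore perturb two systems in
turn.

\begin{thm}\label{thm:words}
Let $\alpha_j\to\id$ in $G$. There is a subsequence of the form
$\alpha_{j(n)}=\gamma_n^1(\gamma_n^0)^{-1}$, where each of
$(\gamma_n^0)_n$ and $(\gamma_n^1)_n$ can be written as
\begin{equation}\label{eq:gamma}
\gamma_n=\Ad u_n\circ
\Big(\prod_{k=1}^4\kappa_{n,k}\beta_k\kappa_{n,k}^{-1}\Big)
(\beta_1\beta_2\beta_3\beta_4)^{-1}.
\end{equation}
Here $\beta_k\in G$ does not depend on $n$, $\kappa_{n,k}\in G_{J_n}$,
and $u_n\to1$ in $U(\cA)$.
\end{thm}
\begin{proof}
Let $\Sigma_{-1}=\Sigma_0$ be the system all of whose entries are $1$.
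We construct systems $\Sigma_s$ of rank at most $s$ and indices
$j(1)<j(2)<\cdots$. Once $\Sigma_{s-2}$ is known, let $O_s$ be given
by Lemma \ref{lem:perturb} for $\Sigma_{s-2}$, $N=s$ and
$\vep=2^{-s}$. We take $O_s$ of diameter less than $2^{-s}$. Put
\[
\rho_{n,s}:=\Ad v_n(\Sigma_{s-2})^*\circ
\alpha_{j(n)}^{(-1)^{s+1}}\circ\Ad v_n(\Sigma_{s-1}).
\]

Suppose that the construction is done up to $s-1$, and that
$\rho_{n,s}\in O_s$ for $n<s$. Choose $j(s)$ so large that
$\alpha_{j(s)}^{\pm1}\in O_s$. Since
$v_s(\Sigma_{s-2})=v_s(\Sigma_{s-1})=1$, we also have
$\rho_{s,s}\in O_s$. The set $O_{s+1}$ is already determined by
$\Sigma_{s-1}$. By the density of $\Ad U_0$, there are $e_n\in U_0$
with
\[
\Ad e_n\in O_s\cap\rho_{n,s}O_{s+1}\quad\mbox{for all }n\leq s.
\]
Lemma \ref{lem:perturb} gives $\Sigma_s$ with
$d(\Sigma_{s-2},\Sigma_s)<2^{-s}$ and
$v_n(\Sigma_s)=v_n(\Sigma_{s-2})e_n$. Then
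$\rho_{n,s+1}=\rho_{n,s}^{-1}\circ\Ad e_n\in O_{s+1}$ for $n\leq s$,
and the induction continues.

Along the odd $s$, the entries $\Ad B_k$, $\Ad y_{n,k}$ and $u_n$ of
$\Sigma_s$ form Cauchy sequences. Call their limits $\beta_k\in G$,
$\kappa_{n,k}\in G_{J_n}$ and $u_n$. The entry $u_n$ equals $1$ when
$s<n$, so its limit satisfies $d_U(u_n,1)\leq2^{1-n}$. Thus
$\Ad v_n(\Sigma_s)$ converges to some $\gamma_n^1$ of the form
\eqref{eq:gamma}. The even $s$ give $\gamma_n^0$ in the same way.
Letting $s\to\infty$ through odd numbers in $\rho_{n,s}\in O_s$, we
get $(\gamma_n^1)^{-1}\alpha_{j(n)}\gamma_n^0=\id$.
\end{proof}

\begin{cor}\label{cor:reduction}
A homomorphism $\pi\colon G\to H$ is continuous if $\pi\circ\Ad$ is
continuous on $U(\cA)$.
\end{cor}
\begin{proof}
In \eqref{eq:gamma}, we have $\pi(\Ad u_n)\to1$ by assumption, and
$\pi(\kappa_{n,k})\to1$ by Lemma \ref{lem:tail}. Since the $\beta_k$
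are fixed, $\pi(\gamma_n)\to1$. So every sequence tending to $\id$ has
a subsequence whose image tends to $1$. As $G$ is metrizable, $\pi$ is
continuous.
\end{proof}

\section{Inner automorphisms of the injective type II$_1$ factor}

In this section, $\cA=\cD=\cR_0$ and $\cN=\C$, so that
$G=\Aut(\cR_0)$. We fix a homomorphism $\pi\colon G\to H$. The norm
closure of the local elements is the CAR algebra $M_{2^\infty}$.

\subsection{Invariant unitaries}
Let $F$ be a full matrix algebra, and put $Q:=F\oti M_2$. We regard
$F$ and $Q$ as the commuting subalgebras $F\oti1\oti1$ and
$1\oti F\oti M_2$ of $F\oti Q$. For $w\in U(F)$, put
$\Delta(w):=w\oti w\oti1$. In the next lemma, it is essential that
$\delta$ does not depend on $F$.

\begin{lem}\label{lem:flip}
For each $\vep>0$ there is $\delta>0$ with the following property. For
every full matrix algebra $F$, there are unitaries
$b_1,\dots,b_8\in F\oti Q$ such that
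\begin{enumerate}
\item $\|b_k-1\|\leq\vep$, and $b_k$ commutes with $\Delta(U(F))$;
\item every $e\in U(F)$ with $\|e-1\|\leq\delta$ equals
$\prod_{k=1}^8b_kx_kb_k^*$ for some $x_k\in U(Q)$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose unitaries $c_1,\dots,c_4\in M_2$ within $\vep$ of $1$ such that
the projections $q_k:=c_ke_{11}c_k^*$ form a basis of $M_2$. For a
unital C$^*$-algebra $P$, the map
\[
P_\sa^4\ni(h_1,\dots,h_4)\mapsto
\prod_{k=1}^4\exp(ih_k\oti q_k)\in U(P\oti M_2)
\]
has bijective derivative at $0$. Hence its range contains a norm
neighborhood of $1$. We apply this to the $\ell^\infty$-product $P$ of
all the algebras $M_d$. It follows that there is $\delta>0$ such that,
for every full matrix algebra $P=F$, the range contains all unitaries
within $\delta$ of $1$.

Let $S\in F\oti F$ be the flip unitary. Put
\[
V:=S\oti e_{11}+1\oti1\oti e_{22},\qquad
b_k:=V(1\oti1\oti c_k)V\quad(1\leq k\leq4).
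\]
Then $V$ is a self-adjoint unitary commuting with $\Delta(U(F))$, so
(1) holds. Since $V(1\oti h\oti e_{11})V=h\oti1\oti e_{11}$, we have
\[
b_k\exp(i\,1\oti h\oti e_{11})\,b_k^*=V\exp(ih\oti1\oti q_k)V
\quad\mbox{for all }h\in F_\sa.
\]
Let $\|e-1\|\leq\delta$. By the choice of $\delta$, there are
$x_1,\dots,x_4\in U(Q)$ with
\[
\prod_{k=1}^4b_kx_kb_k^*
=V(1\oti1\oti e_{11}+e\oti1\oti e_{22})V
=1\oti1\oti e_{11}+e\oti1\oti e_{22}.
\]
Define $b_{k+4}$ and $x_{k+4}$ by conjugating $b_k$ and $x_k$ with
$1\oti1\oti(e_{12}+e_{21})$. These four factors have the product
$e\oti1\oti e_{11}+1\oti1\oti e_{22}$. This proves (2).
\end{proof}

For tuples of unitaries $B=(B_1,\dots,B_8)$, $y=(y_1,\dots,y_8)$ and
$t=(t_0,\dots,t_8)$, we write
\[
\Psi(B,y,t):=t_0\prod_{k=1}^8(B_ky_kB_k^*\,t_k).
\]

\begin{lem}\label{lem:insert}
Let $\delta$ and $b_k$ be as in Lemma \ref{lem:flip}. Let $B$, $y$,
$t$ be tuples in $U(F)$, and put $B_k':=B_kb_k$. For each $e\in U(F)$
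with $\|e-1\|\leq\delta$, there are $y_k'\in y_kU(Q)$ and
$t_k'\in t_kU(Q)$ such that
\[
\Psi(B',y',t')=\Psi(B,y,t)\,e.
\]
\end{lem}
\begin{proof}
Put $K:=U(Q)$ and $g:=\Psi(B,y,t)$. The set of possible values of the
left hand side is
\[
Z:=t_0K\prod_{k=1}^8(B_k\,b_k\,y_kK\,b_k^*\,B_k^*\,t_kK).
\]
For $w\in U(F)$, we have $wK=Kw=\Delta(w)K=K\Delta(w)$. Each of the
unitaries $t_k$, $y_k$, $B_k$, $B_k^*$ in this product is either
adjacent to a factor $K$ or separated from one only by some $t_k$. So
we may replace each of them by its image under $\Delta$. These images
commute with the $b_k$ and normalize $K$. Moving them all to the left,
we get
\[
Z=\Delta(g)K\prod_{k=1}^8(b_kKb_k^*K)=gK\prod_{k=1}^8(b_kKb_k^*K).
\]
This set contains $ge$ by Lemma \ref{lem:flip} (2).
\end{proof}

\begin{prop}\label{prop:CAR}
Let $a_n\in U(M_{2^\infty})$ satisfy $\|a_n-1\|\to0$. Then
$\pi(\Ad a_n)\to1$.
\end{prop}
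\begin{proof}
It suffices to prove this for a subsequence. Let $\delta_s$ be given
by Lemma \ref{lem:flip} for $\vep=2^{-s}$. We may assume that
$\delta_s$ decreases to $0$ and that $\|a_n-1\|\leq\delta_n/2$. Put
$a_n^s:=1$ for $s<n$. For $s\geq n$, choose a local unitary $a_n^s$
with $\|a_n^s-a_n\|\leq\delta_{s+1}/2$. Then
$\|a_n^s-a_n^{s-1}\|\leq\delta_s$ for all $n,s\geq1$.

We construct tuples $B^s$, $y_n^s$, $t_n^s$ of local unitaries with
\begin{equation}\label{eq:Psi}
\Psi(B^s,y_n^s,t_n^s)=a_n^s\quad\mbox{for all }n.
\end{equation}
All entries are $1$ for $s=0$. The entries of $y_n^s$ and $t_n^s$ stay
equal to $1$ while $s<n$, so that \eqref{eq:Psi} is automatic for
these $n$.

At step $s$, take $m\geq s$ such that $F:=\cD_{[1,m]}$ contains all
the entries from step $s-1$ and the unitaries $a_1^s,\dots,a_s^s$.
Realize $Q$ as $\cD_{I_s}$ for a set $I_s$ of $m+1$ even integers
larger than $m$, disjoint from the earlier sets $I_{s'}$. Put
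$B_k^s:=B_k^{s-1}b_k$, with $b_k$ from Lemma \ref{lem:flip} for
$\vep=2^{-s}$. This choice does not depend on $n$. For each $n\leq s$,
Lemma \ref{lem:insert} with $e=(a_n^{s-1})^*a_n^s$ gives $y_n^s$ and
$t_n^s$ satisfying \eqref{eq:Psi}.

Let $s\to\infty$. Each $B_k^s$ converges in norm to a unitary $B_k$.
At step $s\geq n$, the unitaries $y_{n,k}$ and $t_{n,k}$ were
multiplied by unitaries of $\cD_{I_s}$, and these sets $I_s$ are
disjoint subsets of $J_n$. Hence $\Ad y_{n,k}^s$ and $\Ad t_{n,k}^s$
converge to product type automorphisms
$\kappa_{n,k},\lambda_{n,k}\in G_{J_n}$. From \eqref{eq:Psi}, we
obtain
\[
\Ad a_n=\lambda_{n,0}\prod_{k=1}^8
\big(\Ad B_k\circ\kappa_{n,k}\circ\Ad B_k^*\circ\lambda_{n,k}\big).
\]
By Lemma \ref{lem:tail}, $\pi(\kappa_{n,k})$ and $\pi(\lambda_{n,k})$
tend to $1$. Since the $B_k$ are fixed, so does $\pi(\Ad a_n)$.
\end{proof}

\subsection{Unitaries with small support}
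The next proof follows the argument of Kittrell and Tsankov for full
groups \cite{KT}. It uses Broise's theorem \cite{Br} with a uniform
bound: every unitary in a II$_1$ factor is a product of at most $32$
self-adjoint unitaries \cite{DT}.

\begin{lem}\label{lem:support}
If $r_j\in U(\cR_0)$ and $\tau(s(r_j))\to0$, then $\pi(\Ad r_j)\to1$.
\end{lem}
\begin{proof}
Let $W\subset U(\cR_0)$ be a $(\pi\circ\Ad)$-neighborhood. By Lemma
\ref{lem:tail}, $W$ contains the unitary group of the II$_1$ factor
$P:=\cD_{J_m}$ for some $m$. Take non-zero orthogonal projections
$q_l\in P$, $l\in\N$, and apply Lemma \ref{lem:diag} to
$\prod_lU(q_l\cR_0q_l)$. We get $q=q_l$ such that every unitary of
$q\cR_0q$ is the compression of an element of $W^2$ commuting with
$q$.

A self-adjoint unitary of $q\cR_0q$ is conjugate in $q\cR_0q$ to one
of $qPq$. Hence it lies in $W^5$. It follows that
$U(q\cR_0q)\subset W^{160}$.

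Suppose that $r_j\notin W^{162}$ for infinitely many $j$. Write
$U(\cR_0)=\bigcup_lWg_l$, and choose such indices $j(l)$ with
$\sum_l\tau(s(r_{j(l)}))<\tau(q)$. The projection
$f:=\bigvee_lg_l^*s(r_{j(l)})g_l$ has trace less than $\tau(q)$. So
$vfv^*\leq q$ for some unitary $v$. Write $v=wg_l$ with $w\in W$. Then
$wr_{j(l)}w^*=vg_l^*r_{j(l)}g_lv^*$ is supported on $q$. Thus
$r_{j(l)}\in W^{162}$, a contradiction.
\end{proof}

The last ingredient is a form of the non-commutative Lusin theorem
\cite{Sai}. We include the short proof.

\begin{lem}\label{lem:lusin}
Let $0<\delta<1$, and let $u\in U(\cR_0)$ satisfy
$\|u-1\|_2\leq\delta^2$. Then $u=ar$, where $a\in U(M_{2^\infty})$,
$\|a-1\|\leq2\delta$ and $\tau(s(r))\leq2\delta^2$.
\end{lem}
\begin{proof}
Put $\delta_s:=2^{-s}\delta$ and $u_0:=u$. Suppose that
$\|u_s-1\|_2\leq\delta_s^2$. By spectral calculus and Chebyshev's
inequality, $u_s=fr_s$ for unitaries with $\|f-1\|\leq\delta_s$ and
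$\tau(s(r_s))\leq\delta_s^2$. Apply the Kaplansky density theorem to
the logarithm of $f$. This gives $f=a_su_{s+1}$, where $a_s$ is a
local unitary, $\|a_s-1\|\leq\delta_s$ and
$\|u_{s+1}-1\|_2\leq\delta_{s+1}^2$. By induction,
\[
u=a_0\cdots a_s\,u_{s+1}\,r_s\cdots r_0.
\]
The products $a_0\cdots a_s$ converge in norm to a unitary $a$ with
$\|a-1\|\leq2\delta$. Then $r:=a^*u$ is the strong limit of
$r_s\cdots r_0$, so it is supported on $\bigvee_ss(r_s)$.
\end{proof}

\begin{thm}\label{thm:innerR}
For every homomorphism $\pi\colon\Aut(\cR_0)\to H$, the map
$\pi\circ\Ad$ is continuous on $U(\cR_0)$.
\end{thm}
\begin{proof}
Let $u_j\to1$ strongly. By Lemma \ref{lem:lusin}, $u_j=a_jr_j$ for
large $j$, with $a_j\in U(M_{2^\infty})$, $\|a_j-1\|\to0$ and
$\tau(s(r_j))\to0$. Now apply Proposition \ref{prop:CAR} and Lemma
\ref{lem:support}.
\end{proof}

\section{Unitary groups of properly infinite algebras}

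For $B(\ell^2)$, the results of this section are due to Tsankov
\cite{Ts}.

\subsection{Norm continuity}

\begin{prop}\label{prop:norm}
Let $\cA$ be a unital C$^*$-algebra, not necessarily separable, which
contains two isometries with orthogonal ranges. Then every
homomorphism $\pi\colon U(\cA)\to H$ is norm continuous.
\end{prop}
\begin{proof}
Let $W$ be a $\pi$-neighborhood. Take orthogonal projections $q_l$,
$l\in\N$, each equivalent to $1$. The sequences
$(v_l)_l\in\prod_lU(q_l\cA q_l)$ with $\|v_l-q_l\|\to0$ form a
subgroup of $U(\cA)$. Apply Lemma \ref{lem:diag} to it, with $K_l$ the
ball of radius $2^{-l}$. We get $q=q_l$ such that every unitary of
$P:=q\cA q$ close to the unit is the compression of an element of
$W^2$ commuting with $q$. For such a unitary $v$, it follows that
\begin{equation}\label{eq:comm}
vwv^*w^*\in W^8\quad\mbox{for all }w\in U(P)\cap W^2.
\end{equation}

We first show that $W^{32}$ contains a norm neighborhood of the unit
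in $U(P)$. Let $s_1,s_2\in P$ be isometries with orthogonal ranges,
and put $\lambda(x):=s_1xs_1^*+s_2xs_2^*$. Since $\|\lambda\|\leq1$,
the map
\[
x\mapsto[s_1,xs_1^*]+[s_2,xs_2^*]=\lambda(x)-2x
\]
is invertible on $P$. Let $h_1,\dots,h_4$ be the real and imaginary
parts of $s_1$ and $s_2$, and put $D_k:=i[h_k,\cdot\,]$. Then
$P=\sum_kD_k(P)$. Taking real parts gives $P_\sa=\sum_kD_k(P_\sa)$.

By \eqref{eq:onepar}, there are $t_k>0$ with $t_k\|D_k\|<1$ and
$w_k:=\exp(it_kh_k)\in W^2$. On $P_\sa$, the operator
$1-\Ad w_k=1-\exp(t_kD_k)$ is $D_k$ times an invertible operator, so
it has the same range as $D_k$. Therefore the map
\[
P_\sa^4\ni(x_1,\dots,x_4)\mapsto
\prod_{k=1}^4e^{ix_k}w_ke^{-ix_k}w_k^*\in U(P)
\]
has surjective derivative at $0$. The theorem of Graves and
\eqref{eq:comm} prove the claim.

Next we pass from $P$ to $\cA$. Since $q\sim1$, there is a partial
isometry $v$ with $v^*v=1-q$ and $f:=vv^*\leq q$. Put $r:=q-f$. Then
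$v$ generates a copy of $M_2$ with unit $1-r$. Consider
\[
g(t):=\exp(t(v-v^*)),\qquad g'(t):=\exp(it(v+v^*)).
\]
By \eqref{eq:onepar}, there are $t,t'\in(0,\pi/4)$ such that
$(c_1,c_2,c_3,c_4):=(1,g(t),g(-t),g'(t'))$ has all entries in $W^2$.
The projections $f_k:=c_kfc_k^*$ span $M_2$: the first three span the
symmetric matrices, and the fourth is not symmetric. We have
$c_kPc_k^*=(f_k+r)\cA(f_k+r)$. Since $(1-r)\cA(1-r)=M_2\oti f\cA f$,
and $1-r$ is a linear combination of the $f_k$, these four corners
span $\cA$.

Apply the theorem of Graves to
$(x_k)_k\mapsto\prod_kc_ke^{ix_k}c_k^*$ on $P_\sa^4$. We conclude that
$W^{144}$ contains a norm neighborhood of $1$ in $U(\cA)$.
\end{proof}

\subsection{Strong continuity}
We use the non-commutative Egorov theorem \cite{Sai} in the following
form.

\begin{lem}\label{lem:egorov}
Let $\cM$ be an infinite factor, and let $x_j\to0$ strongly in $\cM$.
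After passing to a subsequence, there are mutually equivalent
projections $e_l$, $l\in\N$, with sum $1$ such that
$\lim_j\|x_je_l\|=0$ for every $l$.
\end{lem}
\begin{proof}
Let $\varphi$ be a faithful normal state, $p_0$ a projection and
$\vep>0$. We choose $j_1<j_2<\cdots$ and $p_0\geq p_1\geq\cdots$
inductively. Let $p_k$ be the spectral projection of
$y_k:=p_{k-1}x_{j_k}^*x_{j_k}p_{k-1}$ for $[0,4^{-k}]$, taken in
$p_{k-1}\cM p_{k-1}$. Since $p_{k-1}-p_k\leq4^ky_k$, we have
$\varphi(p_{k-1}-p_k)<2^{-k}\vep$ if $j_k$ is large. Then
$f:=\bigwedge_kp_k$ satisfies $\varphi(p_0-f)\leq\vep$ and
$\|x_{j_k}f\|\leq2^{-k}$.

Start with $p_0=1$, and repeat this on the remaining projection with
$\vep\to0$. Along a diagonal subsequence, we get projections $f_l$
with sum $1$ such that $\|x_jf_l\|\to0$ for all $l$. This property
passes to subprojections and to finite orthogonal sums. So we can cut
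and regroup the $f_l$ into infinitely many projections that are
minimal in type I, of trace one in type II, and non-zero in type III.
\end{proof}

\begin{thm}\label{thm:innerinf}
If $\cM$ is an infinite factor, then every homomorphism
$\pi\colon U(\cM)\to H$ is strongly continuous.
\end{thm}
\begin{proof}
In $M_3\oti\cM$, the three corners given by $e_{aa}+e_{bb}$, $a<b$,
span the whole algebra. By the theorem of Graves, a unitary close to
$1$ in norm is a product of three unitaries supported on these
corners. Every unitary has the form $e^{ih}$ with $\|h\|\leq4$. Taking
roots, we find a constant $c$ such that every unitary of $M_3\oti\cM$
is a product of $c$ unitaries supported on these corners.

Let $u_j\to1$ strongly. It suffices to show that $\pi(u_j)\to1$ along
a subsequence. Apply Lemma \ref{lem:egorov} to $u_j-1$, and write
$\cM=B(\ell^2)\oti\cN$ with $e_l=e_{ll}\oti1$. There are
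$m_j\to\infty$ such that $p_j:=\sum_{l\leq m_j}e_l$ satisfies
$\|(u_j-1)p_j\|\to0$. As $u_j$ is unitary, also $\|p_j(u_j-1)\|\to0$.
Hence the element $p_j+(1-p_j)u_j(1-p_j)$ differs from $u_j$ by $o(1)$
in norm. For large $j$, its polar part $u_j'$ is a unitary supported
on $1-p_j$, and $\|u_j-u_j'\|\to0$. By Proposition \ref{prop:norm},
$\pi(u_ju_j'^*)\to1$.

Split the integers larger than $m_j$ into their residue classes modulo
$3$. This identifies $(1-p_j)\cM(1-p_j)$ with $M_3\oti\cM$. So $u_j'$
is a product of $c$ unitaries, each supported on $\sum_{l\in J}e_l$
for some $J\subset(m_j,\infty)$ with infinite complement. By Lemma
\ref{lem:tail}, $\pi(u_j')\to1$.
\end{proof}

\section{Main theorems and applications}

\subsection{Proof of the main theorems}

\begin{thm}\label{thm:infinite}
The following statements hold.
\begin{enumerate}
\item For an infinite factor $\cM$, the group $\oInt(\cM)$ has the
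automatic continuity property if and only if $\cM$ is full or McDuff.
\item If $\cA$ is a separable unital C$^*$-algebra with
$\cA\cong\cA\oti\cO_2$, then $\oInt(\cA)$ has the automatic continuity
property.
\end{enumerate}
\end{thm}
\begin{proof}
(1). Let $\pi\colon\oInt(\cM)\to H$ be a homomorphism. By Theorem
\ref{thm:innerinf}, $\pi\circ\Ad$ is continuous. If $\cM$ is McDuff,
then $\pi$ is continuous by Corollary \ref{cor:reduction}. If $\cM$ is
full, then $\Ad\colon U(\cM)\to\oInt(\cM)$ is a continuous surjection
of Polish groups. It is therefore open, and again $\pi$ is continuous.

Suppose that $\cM$ is neither full nor McDuff. Connes proved that a
factor is McDuff if and only if $\oInt(\cM)/\Int(\cM)$ is non-abelian
\cite[Theorem 2.2.1]{Co}. So this quotient is a non-trivial abelian
group, and it has a non-trivial character. We get a non-trivial
homomorphism $\oInt(\cM)\to\T$ with dense kernel, which cannot be
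continuous.

(2). Combine Proposition \ref{prop:norm} with Corollary
\ref{cor:reduction}.
\end{proof}

\begin{thm}\label{thm:main}
The groups $\Aut(\cR_0)$, $\Aut(\cO_2)$ and $\Aut(\cR_\infty)$ have
the automatic continuity property.
\end{thm}
\begin{proof}
For $\cR_0$, combine Theorem \ref{thm:innerR} with Corollary
\ref{cor:reduction}. We have $\cO_2\cong\cO_2\oti\cO_2$ and
$\Aut(\cO_2)=\oInt(\cO_2)$. The factor $\cR_\infty$ is McDuff, and
$\Aut(\cR_\infty)=\oInt(\cR_\infty)$ by \cite[Theorem 1]{KST}. So
Theorem \ref{thm:infinite} applies to these two algebras.
\end{proof}

\subsection{Applications}

\begin{cor}\label{cor:out}
Let $\cA$ be $\cR_0$, $\cO_2$ or $\cR_\infty$.
\begin{enumerate}
\item The group $\Aut(\cA)$ has exactly one Polish group topology.
\item Every action of $\Aut(\cA)$ by linear isometries on a separable
Banach space, or by homeomorphisms on a compact metrizable space, is
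continuous.
\item Every homomorphism from $\Out(\cA)$ into a separable topological
group is trivial. In particular, $\Out(\cA)$ has no proper subgroup of
countable index and no non-trivial unitary representation on a
separable Hilbert space.
\end{enumerate}
\end{cor}
\begin{proof}
(1). The identity map into any other Polish group topology is
continuous, and hence a homeomorphism.

(2). The isometry group and the homeomorphism group in question are
Polish, and they act continuously.

(3). The composition with the quotient map is continuous on
$\Aut(\cA)$ and trivial on the dense subgroup $\Int(\cA)$. For the
last assertion, take as target the permutation group of a countable
set or the unitary group of a separable Hilbert space.
\end{proof}

By the classification of injective factors, an infinite injective
factor is either $B(\ell^2)$, which is full, or a McDuff factor.
Together with the case of $\cR_0$, this gives the following.

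\begin{cor}
For every infinite dimensional injective factor $\cM$, the group
$\oInt(\cM)$ has the automatic continuity property.
\end{cor}

\begin{rem}
One cannot replace $\oInt(\cM)$ by $\Aut(\cM)$ here. In type
II$_\infty$, and in type III$_\lambda$ with $0<\lambda<1$, the
Connes--Takesaki module is a continuous, hence open, homomorphism of
$\Aut(\cM)$ onto $\R$ or $\T$. Its composition with a discontinuous
character is discontinuous.
\end{rem}

\section{Concluding remarks and Problems}

We have not settled the case of non-injective II$_1$ factors. The
obstruction in Theorem \ref{thm:infinite} (1) applies to them, and so
does Corollary \ref{cor:reduction} when they are McDuff. What is
missing is Theorem \ref{thm:innerR}, whose proof copies larger and
larger matrix subalgebras into remote tensor factors.

\begin{prob}
Does $\oInt(\cM)$ have the automatic continuity property for every
McDuff factor $\cM$ of type II$_1$?
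\end{prob}

In case (C), both the norm estimate for the tower and Proposition
\ref{prop:norm} rely on projections. This leaves the following
question.

\begin{prob}
Does the automorphism group of the Jiang--Su algebra have the
automatic continuity property?
\end{prob}

\end{document}
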